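# Diagonals of rational functions and Christol's conjecture in weight one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Christol's conjecture for every hypergeometric series ${}_3F_2$ with rational parameters, and for hypergeometric series of any order and height at most two. In particular, Christol's 1987 test case ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1;t)$ is the diagonal of a rational function in three variables. We characterize geometrically all diagonals with irreducible minimal equation, and determine the exact number of variables they need. We also prove the conjecture for the periods of every family of abelian varieties whose monodromy has no unitary constituent.

## 1. Introduction

Fresán, Lam and Qin [FLQ] showed that $G$-functions cannot all be built from hypergeometric series. Two conjectural descriptions remain. The Bombieri–Dwork conjecture says that $G$-functions come from geometry. Christol's conjecture gives a closed formula for those with integer coefficients.

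Let $R=P/Q\in\mathbb C(x_1,\dots,x_m)$ with $Q(0)\ne0$, and let $\sum r_ix^i$ be its Taylor series. Its *diagonal* is $\operatorname{Diag}R=\sum_n r_{n,\dots,n}t^n$. Write $\mathcal D_m$ for the set of diagonals in $m$ variables.

A series $f$ over a number field is *globally bounded* if its conjugates converge near $0$ and $c'f(ct)$ has integral coefficients for some integers $c,c'\geq1$. It is *D-finite* if it satisfies a linear differential equation with polynomial coefficients.

**Christol's conjecture** [Ch87, Ch90]. *Every globally bounded D-finite series is a diagonal.*

### Hypergeometric series

The standard test cases are the series

$$F(a;b)=\sum_{n\ge0}\frac{(a_1)_n\cdots(a_r)_n}{(b_1)_n\cdots(b_r)_n}\,t^n,\qquad a_i,b_j\in\mathbb Q\setminus\mathbb Z_{\le0}.$$

The classical ${}_rF_{r-1}$ is the case $b_r=1$. The *height* is $h=\#\{j:b_j\in\mathbb Z\}-\#\{i:a_i\in\mathbb Z\}$.

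Christol settled the two extreme cases: $h\le 1$, and all $b_j$ integral. In between, he asked about

$${}_3F_2\left(\tfrac19,\tfrac49,\tfrac59;\tfrac13,1;t\right).\tag{1}$$

About a hundred similar potential counterexamples were listed in [BBCHM]. Abdelaziz, Koutschan and Maillard [AKM] and Bostan and Yurkevich [BY] settled families whose parameters form arithmetic progressions, using explicit identities. The series (1) remained open. See [Li, §3] for a recent account of the conjecture.

**Theorem A.** *Every globally bounded series $F(a;b)$ of height at most $2$ is the diagonal of a rational function in $\mathbb Q(x,y,z)$. Every globally bounded ${}_3F_2$ with rational parameters is a diagonal.*

This covers (1) and the whole list of [BBCHM]. It also covers every integral factorial ratio $\prod(p_in)!/\prod(q_jn)!$ with $\sum p_i=\sum q_j$ and two more factorials in the denominator than in the numerator.

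### A characterization of diagonals

Let $f\neq 0$ be a power series whose minimal operator $L\in\mathbb C(t)[\partial]$ is Fuchsian. Let $M_f$ be the differential module generated by $f$. Throughout, $N$ denotes the logarithm of the unipotent part of the local monodromy at $0$.

Let $\nu$ be the largest integer with $N^\nu\neq0$ on the solution space $\operatorname{Sol}(L)$. It is the highest power of $\log t$ in a local solution. We say that one module *occurs in* another if it is isomorphic to a subquotient of it.

**Theorem B.** *Suppose $L$ is irreducible. The following are equivalent.*

1. *$f$ is a diagonal.*
2. *$f\in\mathcal D_{\nu+2}$.*
3. *$f\in N^\nu\operatorname{Sol}(L)$, and $M_f$ occurs in $H^\nu_{\rm dR}(X)$ for some smooth projective $\mathbb C(t)$-scheme $X$.*

*If these hold and $f$ is not rational, the least possible number of variables is exactly $\nu+2$.*

The formula $\nu+2$ was conjectured, under a self-duality hypothesis, by Hassani, Maillard and Zenine [HMZ]. Harder and Kramer-Miller [HKM] proved the lower bound and left the upper bound open.

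**Corollary C.** *Let $F=F(a;b)$ be globally bounded of height $h$, with $b_r=1$ and all $a_i-b_j\notin\mathbb Z$. Then $F$ is a diagonal if and only if $M_F$ occurs in $H^{h-1}_{\rm dR}$ of a smooth projective $\mathbb C(t)$-scheme. Grothendieck's generalized Hodge conjecture implies that this always holds.*

### Abelian integrals

**Theorem D.** *Let $A$ be an abelian variety over $\overline{\mathbb Q}(t)$ whose monodromy on $H^1(A_t,\mathbb C)$ has no nonzero unitary subrepresentation. Let $f$ be globally bounded, and suppose that $M_f$ occurs in $H^1_{\rm dR}(A)$. Then $f$ is a period over a class in $N\,H_1(A_t,\mathbb C)$, and $f\in\mathcal D_3$.*

The hypothesis holds, for example, when the monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. When $N=0$, the theorem says that there is no nonzero globally bounded solution. This is the André–Christol conjecture for these equations. Lam and Litt [LL] had proved that conjecture for families of elliptic curves, and for Picard–Fuchs equations at initial conditions given by cycle classes.

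**Corollary E.** *Let $L$ be an irreducible second-order operator over $\overline{\mathbb Q}(t)$, of geometric origin, with infinite local monodromy at some point. Then every globally bounded solution of $L$ lies in $\mathcal D_3$. Moreover, Siegel's problem as posed in [FLQ] already has a negative answer within $\mathcal D_3$.*

### Method and limits

Christol showed that diagonals are periods over vanishing tori [Ch85]; see also [An89, Ch. IX]. Euler's integral realizes (1) in $H^2$ of a family of surfaces. Its equation has $N^2=0$, so that realization is of no use here.

We show that global boundedness forces every Galois conjugate of the equation to have Hodge level $h-1$. We then renumber the Hodge filtration separately on each conjugate, as in van Geemen's half twists [vG]. For $h=2$ this produces a family of abelian varieties, and the vanishing cycles of a curve inside it give the diagonal.

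We do not prove Christol's conjecture in general. For $h\ge3$ we obtain only Corollary C. The proofs show that the rational functions exist but do not write them down.

We freely use the Riemann–Hilbert correspondence and Deligne's theorem that the algebraic monodromy group of a smooth projective family has semisimple identity component [De71, §4.2]. In particular, its monodromy representation is semisimple.

## 2. Vanishing tori give diagonals

**Lemma 2.1.**

(a) *$\mathcal D_m$ is a vector subspace of $\mathcal D_{m+1}$. It is stable under $\theta=t\,d/dt$ and under multiplication by rational functions regular at $0$. Hadamard products of diagonals are diagonals.*

(b) *If $\sum u_nt^n\in\mathcal D_m$, then $\sum u_{en+\mu}t^n\in\mathcal D_m$ for all integers $e\ge1$ and $\mu\ge0$.*

(c) *The diagonal of an algebraic power series in $m$ variables lies in $\mathcal D_{m+1}$.*

(d) *If $f\in\mathcal D_m$ has coefficients in a number field $K$, the rational function can be chosen over $K$.*

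*Proof.* (a) Use $R(x_1x_{m+1},x_2,\dots,x_m)$, $x_1\partial_1R$, $q(x_1\cdots x_m)R$ and $R(x)R'(y)$.

(b) Rational power series are stable under $R\mapsto (R-R|_{x_i=0})/x_i$. They are also stable under averaging over $x_i\mapsto\zeta x_i$ with $\zeta^e=1$ and then replacing $x_i^e$ by $x_i$. Apply these operations in each variable.

(c) This is also in [HKM]. By [DL, Thm. 6.2], an algebraic series $g(y)$ equals $\sum_i r_{i,|i|}y^i$ for some rational series $\sum r_{i,j}y^iz^j$ in one more variable. Thus $\operatorname{Diag}g=\sum r_{n,\dots,n,mn}t^n$. Extract the exponents of $z$ divisible by $m$, as in (b).

(d) The coefficients of $P$ and $Q$, together with $1/Q(0)$, generate a finitely generated $\overline{\mathbb Q}$-algebra. Specialize it to $\overline{\mathbb Q}$, and then average the conjugates over $K$. ∎

Let $\mathcal X$ be a smooth variety, projective of relative dimension $n$ over a Zariski neighbourhood of $0$ in the $s$-line. Suppose it is *semistable*, meaning that $X_0$ is a reduced simple normal crossings divisor.

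Let $\Sigma$ be the finite set where $n+1$ components of $X_0$ meet. For $P\in\Sigma$, choose local equations $y_0,\dots,y_n\in\mathcal O_{\mathcal X,P}$ of these components with $y_0\cdots y_n=s$. For small $s\ne 0$, the equations $|y_1|=\dots=|y_n|=\varepsilon$ define a torus $T_P\subset X_s$ near $P$.

**Proposition 2.2.**

(a) *$N^nH_n(X_s,\mathbb C)$ is contained in the span of the $T_P$.*

(b) *Let $W$ be a Zariski neighbourhood of $\Sigma$, and let $\beta$ be a regular $n$-form on its generic fibre. Then $s^\mu\int_{T_P}\beta\in\mathcal D_{n+2}$ for all large integers $\mu$.*

*Proof.* (a) The nearby-cycles spectral sequence $H^p(X_0,R^q\psi\,\mathbb C)\Rightarrow H^{p+q}(X_s)$ gives a filtration $H^n(X_s)=L^0\supset\dots\supset L^{n+1}=0$. Since $X_0$ is reduced with normal crossings, monodromy acts trivially on the sheaves $R^q\psi\,\mathbb C$. Hence $NL^p\subset L^{p+1}$, and $N^nL^1=0$.

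The sheaf $R^n\psi\,\mathbb C$ is supported on $\Sigma$, with stalks $H^n(T_P)$. So $L^1$ is the annihilator of the tori. Now dualize.

(b) For large $\mu$ we can write $s^\mu\beta=g\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_n}{y_n}$ with $g\in\mathcal O_{\mathcal X,P}$. The expansion of $g$ in $y_0,\dots,y_n$ is algebraic. Substituting $y_0=s/(y_1\cdots y_n)$ and integrating gives $(2\pi i)^n\operatorname{Diag}g$. Apply Lemma 2.1(c). ∎

**Corollary 2.3.** *Let $X$ be smooth and projective over $\mathbb C(t)$, let $\omega\in H^n_{\rm dR}(X)$, and let $\gamma\in N^nH_n(X_t,\mathbb C)$. If $f=\int_\gamma\omega$ is a power series, then $f\in\mathcal D_{n+2}$.*

*Proof.* Multiply components of $X$ by projective spaces if necessary, and take linear sections of dimension $n$. By weak Lefschetz, $H_n$ of the result surjects onto $H_n(X_t)$. So we may assume that $X$ has pure dimension $n$.

After a base change $t=s^e$, there is a projective semistable model [KKMS]. Choose an affine neighbourhood $W$ of $\Sigma$. On its generic fibre, $\omega$ is represented by a regular $n$-form. Proposition 2.2 gives $s^\mu f(s^e)\in\mathcal D_{n+2}$. Conclude by Lemma 2.1(b). ∎

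## 3. Proof of Theorem B

Assume (3). By semisimplicity, $M_f$ embeds in $H^\nu_{\rm dR}(X)$. Let $\omega$ be the image of $f$. Integration of $\omega$ is an equivariant surjection $H_\nu(X_t,\mathbb C)\to\operatorname{Sol}(L)$. Hence $f=\int_\gamma\omega$ with $\gamma\in N^\nu H_\nu$, and Corollary 2.3 gives (2). Clearly (2) implies (1).

Now suppose $f=\operatorname{Diag}(P/Q)$ in variables $x_0,\dots,x_n$, with $n\ge1$. We prove (3) and the inequality $\nu\le n-1$. Since $\mathcal D_1$ consists of rational functions, this completes the proof.

**Step 1: $f$ is a period over a class of lowest weight.** Put $x_0=t/(x_1\cdots x_n)$ and

$$\mathcal U=\{(t,x_1,\dots,x_n)\in\mathbb A^1\times\mathbb G_m^n: Q(x_0,\dots,x_n)\neq0\}.$$

The projection $\pi:\mathcal U\to\mathbb A^1$ is smooth, including over $0$. For small $\varepsilon$, the torus $T=\{|x_1|=\dots=|x_n|=\varepsilon\}$ lies in $\mathcal U_t$ for all $t$ near $0$, and

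$$f(t)=\frac1{(2\pi i)^n}\int_T\frac PQ\,\frac{dx_1}{x_1}\cdots\frac{dx_n}{x_n}.\tag{2}$$

Over a Zariski open set, the groups $H_n(\mathcal U_t)$ form an admissible variation of mixed Hodge structure. Call its weight filtration $W$. By [De71, §3.2], $\operatorname{Gr}^W_{m-2n}$ is, up to Tate twist, a subquotient of $H_m$ of a smooth projective family $Y_m$ of dimension $m$. In particular, $N^{m+1}=0$ on it.

Only $0\le m\le n-1$ occurs. Indeed, $W_nH^n(\mathcal U_t)$ is the image of $H^n(\mathbb P^n)$, and this image is zero because $\mathcal U_t\subset\mathbb A^n$.

Let $V$ be the limit mixed Hodge structure at $0$, with complex coefficients. Its weight filtration induces on $\operatorname{Gr}^W_w$ the monodromy filtration centred at $w$. So all weights of $V$ are at least $-2n$, and

$$\text{the part of }\operatorname{Gr}^W_{m-2n}V\text{ of limit weight }-2n\text{ is the image of }N^m.\tag{3}$$

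Integration over $T\subset\mathcal U_0$ is the iterated residue $H^n(\mathcal U_0)\to\mathbb Q(-n)$ at the origin. So $[T]\in H_n(\mathcal U_0)$ has weight $-2n$.

The map $H_n(\mathcal U_0)\to V$ that moves cycles to nearby fibres is a morphism of mixed Hodge structures. Indeed, it is dual to the map induced by
$$\psi_t\pi_*\mathbb Q\to\pi_{0*}\psi_t\mathbb Q=\pi_{0*}\mathbb Q,$$
which is a morphism of complexes of mixed Hodge modules [Sa]. Therefore $T\in V$ has weight $-2n$.

**Step 2: the limit grading normalizes monodromy.** This is the argument of [An92]. Let $G\subset \mathrm{GL}(V)$ be the Zariski closure of the global monodromy. Let $y:\mathbb G_m\to\mathrm{GL}(V)$ be the weight grading given by Deligne's splitting of $V$. It preserves all mixed Hodge substructures of all tensor constructions on $V$. In particular it preserves $W$. The vector $T$ has $y$-weight $-2n$.

By Chevalley's theorem, $G$ is the stabilizer of a line in a tensor construction. The reductive quotient of $G^\circ$ is semisimple, so $G$ acts on this line by a character of finite order. Taking a tensor power, we see that $G$ is the stabilizer of a tensor $w$.

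By the theorem of the fixed part [SZ, §4], the $G$-invariant tensors form a mixed Hodge substructure. So $G$ fixes $y(z)w$ for all $z$. Hence $y$ normalizes $G$.

Put $G'=G\cdot y(\mathbb G_m)$. Since $G'/G$ is a torus, a $G'$-module that is semisimple under $G$ is semisimple under $G'$.

**Step 3: conclusion.** Let $\Lambda\subset V$ be the span of $G\cdot T$, and let $\bar\Lambda$ be its largest $G$-semisimple quotient. Both are $G'$-modules.

Integrating the form in (2) gives a $G$-map $\Lambda\to\operatorname{Sol}(L)$ that sends $T$ to $f$. It factors through $\bar\Lambda$ because $L$ is irreducible.

Decompose $\bar\Lambda=\bigoplus\Lambda_i$ into simple $G'$-modules. Write $T=\sum T_i$ accordingly, and let $f_i$ be the image of $T_i$ in $\operatorname{Sol}(L)$. Each $T_i$ has $y$-weight $-2n$. By Jordan–Hölder and semisimplicity, $\Lambda_i$ is $G'$-isomorphic to a direct summand of some $\operatorname{Gr}^W_{m-2n}V$. By (3), $T_i\in N^m\Lambda_i$.

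Suppose $f_i\ne0$. Then $\Lambda_i$ surjects onto $\operatorname{Sol}(L)$, so $N^{m+1}=0$ there. Also $0\neq f_i\in N^m\operatorname{Sol}(L)$. Hence $m=\nu$.

It follows that $\nu\le n-1$, that $M_f$ occurs in $H^\nu_{\rm dR}(Y_\nu)$, and that $f=\sum f_i\in N^\nu\operatorname{Sol}(L)$. ∎

## 4. Hypergeometric series

### 4.1. Renumbering Hodge filtrations

The *level* of a complex variation of Hodge structure is the difference between its largest and smallest Hodge indices $p$. A variation is *effective* if all its types $(p,q)$ have $p,q\geq0$.

**Lemma 4.1.** *Let $E$ be a CM field. Let $\mathbb V$ be an absolutely irreducible $E$-local system on a smooth complex algebraic curve, with a monodromy-stable lattice. Suppose that for every $\sigma:E\to\mathbb C$, the system $\mathbb V_\sigma$ underlies a polarizable complex variation of level $\nu$. Then $\mathbb V$, viewed over $\mathbb Q$, underlies a polarizable effective variation of weight $\nu$ on which $E$ acts.*

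*If $\nu=0$, it has finite monodromy. If $\nu=1$, it is $H^1$ of an abelian scheme.*

*Proof.* We have $\mathbb V\otimes_{\mathbb Q}\mathbb C=\bigoplus_\sigma\mathbb V_\sigma$. Choose one $\sigma$ in each conjugate pair. Renumber the types of $\mathbb V_\sigma$ as $(p,\nu-p)$ with $0\le p\le\nu$, and give $\mathbb V_{\bar\sigma}$ the conjugate variation. This defines an effective variation that is polarizable over $\mathbb R$.

Consider the $\mathbb Q$-vector space of flat $(-1)^\nu$-symmetric forms $\phi$ on $\mathbb V$ satisfying $\phi(ex,x')=\phi(x,\bar ex')$ for $e\in E$. By Schur's lemma, its real points are the sums of real multiples of the polarizations of the summands $\mathbb V_\sigma\oplus\mathbb V_{\bar\sigma}$. The polarizations therefore form a nonempty open subset, which contains a rational point.

For $\nu=0$, monodromy preserves a lattice and a definite form. For $\nu=1$, use the equivalence between abelian schemes and polarizable effective integral variations of weight one [De71, 4.4.3]. ∎

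### 4.2. Christol's criterion

Let $d\ge3$ be a common denominator of the parameters. Let $\langle x\rangle\in(0,1]$ be the representative of $x$ modulo $\mathbb Z$. Write $x\preceq x'$ if $\langle x\rangle<\langle x'\rangle$, or if $\langle x\rangle=\langle x'\rangle$ and $x\ge x'$.

Christol [Ch87] proved that $F(a;b)$ is globally bounded if and only if

$$\#\{i:ka_i\preceq x\}-\#\{j:kb_j\preceq x\}\ge0\tag{4}$$

for all real $x$ and all $1\le k\le d$ prime to $d$. Assume (4). We make two reductions, and both preserve the height.

*First reduction* (compare the contraction in [FY]). Suppose some $a_i-b_j$ is a nonnegative integer, and choose a pair for which this integer is least. Deleting the pair preserves (4). This is clear if $a_i=b_j$. Otherwise, minimality shows that the left side of (4) is at least $1$ for $ka_i\preceq x\prec kb_j$.

The deleted factor $(a_i)_n/(b_j)_n$ is a polynomial in $n$. By Lemma 2.1(a), we may therefore assume

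$$a_i\equiv b_j \pmod{\mathbb Z}\ \Longrightarrow\ a_i<b_j.\tag{5}$$

If no parameters remain, the series is rational. Otherwise, within each class modulo $\mathbb Z$, the $b$'s precede the $a$'s. The integer class comes last and the final count is $0$. So (4) forces every $a_i\notin\mathbb Z$, and exactly $h$ of the $b_j$ are integers.

For $x\in(0,1)$ different from all $\langle ka_i\rangle$ and $\langle kb_j\rangle$, put

$$\xi_k(x)=\#\{i:\langle ka_i\rangle<x\}-\#\{j:\langle kb_j\rangle<x\}.$$

Counting complements gives $\xi_{-k}(1-x)=h-\xi_k(x)$. Therefore

$$0\le\xi_k\le h,\qquad \xi_k=0\text{ near }0,\qquad\xi_k=h\text{ near }1.\tag{6}$$

Suppose a nonintegral class $c$ contains $m$ of the $a_i$ and $m'$ of the $b_j$. Let $l_k$ be the value of $\xi_k$ just to the left of $\langle kc\rangle$. Then (4) gives $l_k\ge m'$, and the symmetry gives $l_{-k}=h-(l_k+m-m')$. Hence

$$m'\le l_k\le h-m.\tag{7}$$

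In particular, $h\geq1$.

*Second reduction.* Let $\mu+1$ be the least integer among the $b_j$. Subtracting $\mu$ from all parameters preserves (4) and (5). The new coefficients satisfy $u'_{n+\mu}=u'_\mu u_n$ with $u'_\mu\neq0$. By Lemma 2.1(b), we may assume $b_r=1$. Then $F=F(a;b)$ is annihilated by

$$L(a;b)=\prod_j(\theta+b_j-1)-t\prod_i(\theta+a_i).$$

### 4.3. The irreducible case

Suppose no $a_i-b_j$ is an integer. We use two known results.

**Monodromy** (Levelt; see [BH, §§2–3]). The monodromy of $L(a;b)$ is irreducible. It is generated by the companion matrices of $\prod(X-e^{2\pi ia_j})$ and $\prod(X-e^{2\pi ib_j})$. At $0$ there is one Jordan block for each eigenvalue. At $1$, the monodromy minus the identity has rank one.

**Hodge numbers** [Fe, Thm. 1]. The local system underlies a polarizable complex variation. Order the $\langle b_j\rangle$ increasingly. Up to a common shift, and a reversal on passing to the dual, its Hodge indices are

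$$\rho(j)=\#\{i:\langle a_i\rangle<\langle b_j\rangle\}-j,\qquad 1\le j\le r.$$

Put $E=\mathbb Q(\zeta_d)$ and $U=\mathbb P^1\setminus\{0,1,\infty\}$. By the first result, there is an $E$-local system $\mathbb V$ on $U$, with a stable lattice, whose component $\mathbb V_k$ is dual to $\operatorname{Sol}L(ka;kb)$ for each $k\in(\mathbb Z/d)^\times$. Thus $\mathbb V_1$ is the system of flat sections of $M_F$.

**Proposition 4.2.** *The system $\mathbb V$ underlies a polarizable effective variation of weight $h-1$. Moreover, $\nu=h-1$ and $F\in N^{h-1}\operatorname{Sol}L(a;b)$.*

*Proof.* For the parameters $(ka;kb)$, the number $\rho(j)$ is the value reached by $\xi_k$ after its $j$-th unit step down. The last $h$ steps take place at $x=1$. By (6), all these values lie in $[0,h-1]$, and the last $h$ steps attain both endpoints. So every $\mathbb V_k$ has level $h-1$, and Lemma 4.1 applies.

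At $0$, the Jordan block with eigenvalue $1$ has size $h$. The other blocks have size at most $h$, by (7). The series $F$ is invariant under local monodromy, so it spans the image of $N^{h-1}$ on the first block. ∎

If $h=1$, then $M_F$ occurs in $H^0$ of a finite cover. If $h=2$, it occurs in $H^1$ of an abelian scheme. Theorem B and Lemma 2.1(d) now prove the first assertion of Theorem A in the irreducible case.

**Example.** For (1), take $d=9$. The parameters appear in the order $abaabb$ for $k=1,4,7$, and in the order $aababb$ for $k=2,5,8$. The Hodge numbers are $(2,1)$ and $(1,2)$ respectively. So (1) is a vanishing-cycle period of a family of nine-dimensional abelian varieties with an action of $\mathbb Z[\zeta_9]$.

### 4.4. Proof of Corollary C

The equivalence follows from Proposition 4.2 and Theorem B.

By Katz's construction of rigid local systems [Ka, Thm. 8.4.1], $\mathbb V_1$ is a faithful $\mu_d$-eigenspace in the top-weight part of the compactly supported cohomology of a smooth family. Hence, over a dense open set, the $E$-local system $\mathbb V$ also underlies a subvariation $\mathbb V'$ of the cohomology of a smooth projective family.

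The Hodge structure $P=\operatorname{Hom}_{E,\pi_1}(\mathbb V',\mathbb V)$ has rank one over $E$. It is therefore of CM type, and occurs up to Tate twist in the cohomology of an abelian variety. Since $\mathbb V=\mathbb V'\otimes_EP$, we obtain $\mathbb V(-c)\subset H^{h-1+2c}(X_t)$ for some smooth projective family $X$ and some $c\ge0$.

Because $\mathbb V$ is effective, the generalized Hodge conjecture places a very general fibre of $\mathbb V(-c)$ in the image of a Gysin map from $H^{h-1}(Y)(-c)$, with $Y$ smooth and projective. Spread $Y$ and its map to $X$ out over a finite extension of $\mathbb C(t)$, and regard $Y$ as a $\mathbb C(t)$-scheme. By Frobenius reciprocity, $M_F$ occurs in $H^{h-1}_{\rm dR}(Y)$. ∎

## 5. The reducible case of Theorem A

Keep the reductions of §4.2, with $h\le2$. Suppose some class modulo $\mathbb Z$ contains both an $a_i=c$ and a $b_j$. By (7), we have $h=2$, $m=m'=1$, and $l_k=1$ for all $k$. By (5), $b_j=c+q$ with $q\geq1$. This pair contributes the factor $(c)_q/(n+c)_q$.

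Delete all such pairs, and call the remaining parameters $(a;b)$. The functions $\xi_k$ are unchanged. The new series $f=\sum v_nt^n$ is globally bounded of height $2$, and its equation is irreducible. The product of the deleted factors has only simple poles. By partial fractions, it suffices to prove the following.

**Proposition 5.1.** *Suppose $c\in\frac1d\mathbb Z$ is congruent to none of the parameters of $f$, and $\xi_k(\langle kc\rangle)=1$ for all $k$. Then $\sum v_nt^n/(n+c)\in\mathcal D_3$.*

*Proof.* **Step 1: a Hodge type.** Let $x\in(0,1)$ be rational and not a jump of $\xi_k$. Let $\mathbb V_{k,x}$ be the dual of $\operatorname{Sol}L(ka-x;kb-x)$. It is the twist of $\mathbb V_k$ obtained by multiplying solutions by $t^x$, so it inherits the types $(1,0)$ and $(0,1)$.

It has no invariants at $0$ or $\infty$, and its invariants at $1$ have dimension $r-1$. With $j:U\to\mathbb P^1$ the inclusion, the Euler characteristic formula shows that $I_{k,x}=H^1(\mathbb P^1,j_*\mathbb V_{k,x})$ has dimension one. The groups $H^0$ and $H^2$ vanish.

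Let $\mathcal V^{\ge0}$ and $\mathcal V^{>-1}$ be the Deligne extensions with residue eigenvalues in $[0,1)$ and $(-1,0]$. Zucker's description of the Hodge structure on $I_{k,x}$ [Zu] gives

$$h^{2,0}=\chi(F^1\mathcal V^{>-1}\otimes\Omega^1_{\mathbb P^1}),\qquad h^{0,2}=-\chi(\mathcal V^{\ge0}/F^1).$$

The two extensions agree at $0$ and $\infty$. At $1$, they and their Hodge subbundles differ in a way that is independent of $x$. So Riemann–Roch and the residue formula give, up to additive constants independent of $x$,

$$h^{2,0}-h^{0,2}=\deg\mathcal V^{\ge0}=-\sum_j\langle x-kb_j\rangle-\sum_i\langle ka_i-x\rangle=-\xi_k(x).$$

The left side lies in $[-1,1]$, while $\xi_k$ takes both values $0$ and $2$. This determines the constant: $h^{2,0}-h^{0,2}=1-\xi_k(x)$.

Now $I=\bigoplus_kI_{k,\langle kc\rangle}$ is a rational Hodge structure, since it is the cohomology of a finite-order twist of $\mathbb V$ defined over $E$. By our hypothesis, $I$ has type $(1,1)$.

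**Step 2: a class in $I$.** Regard $t^cf$ as the generator of the connection on $U$ defined by $L(a-c;b-c)$. Let $\kappa\in H^1(U,\mathbb V_{1,\langle c\rangle})$ be the de Rham class of $t^cf\,dt/t$.

We claim that $\kappa\in I_{1,\langle c\rangle}$. Equivalently, it vanishes on punctured discs around $0$, $1$ and $\infty$. At $0$ and $\infty$ the local cohomology is zero. At $1$ the condition is that $\operatorname{Res}_{t=1}u\,dt/t=0$ for every single-valued local solution $u$.

These solutions form a space of dimension $r-1$. The leading coefficient of the operator has a simple zero at $1$, so there are $r-1$ independent holomorphic solutions. Thus every such $u$ is holomorphic, which proves the claim.

**Step 3: the Lefschetz (1,1) theorem.** Cutting the abelian scheme of Lemma 4.1 by hyperplanes gives a family of curves whose $H^1$ contains $\mathbb V$ as a subvariation. Make a base change $t=s^e$, with $d\mid e$, after which this family has a smooth projective model $\pi:\mathcal C\to\mathbb P^1_s$ that is semistable at $0$.

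Let $\omega$ be the relative de Rham class corresponding to $f\in M_f$. By Propositions 4.2 and 2.2(a), $f=\int_\gamma\omega$ for a linear combination $\gamma$ of the vanishing circles $T_P$.

The twist by $t^c$ becomes trivial on the $s$-line. So $I$ maps to $H^1(\mathbb P^1_s,j_*R^1\pi_*\mathbb Q)$, which is a subquotient of the Hodge structure $H^2(\mathcal C)$ [Zu, §15]. By Step 1 and the Lefschetz (1,1) theorem, the image of $\kappa$ lifts to a complex linear combination of Chern classes of line bundles.

Choose an affine neighbourhood $W$ of the finite set $\Sigma$ on which these line bundles are trivial. Remove finitely many fibres from $W$, and represent $\omega$ there by a $1$-form $\tilde\omega$. On this affine open set, $\kappa$ vanishes and is represented by $t^c\frac{dt}t\wedge\tilde\omega$. Hence

$$t^c\,\frac{dt}t\wedge\tilde\omega=d\beta$$

for an algebraic $1$-form $\beta$. Integrating over $\gamma$ gives $d\int_\gamma\beta=t^cf\,dt/t$. Thus

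$$\int_\gamma\beta=\text{constant}+\sum_n\frac{v_n}{n+c}\,s^{e(n+c)}.$$

No exponent $e(n+c)$ is zero, because $c\notin\mathbb Z$. Proposition 2.2(b) and Lemma 2.1(b) finish the proof. ∎

This proves the first assertion of Theorem A. A ${}_3F_2$ of height greater than $2$ has all $b_j$ integral and no $a_i$ integral. It is then the Hadamard product of three series $F(a_i;b_i)$, each of height one and satisfying (4). So it too is a diagonal, and Theorem A is proved. ∎

## 6. Abelian integrals

We use the following case of the $p$-curvature conjecture, due to the Chudnovskys, André and Bost. It is [Bo, Thm. 2.9] for the group $\mathbb G_a$.

> $(*)$ A closed $1$-form on a smooth variety over a number field is exact if its reduction modulo almost every prime is locally exact.

### Proof of Theorem D

**Step 1: an integral flat section.** Replacing $t$ by a root of $t$, we may assume that $A$ has semistable reduction at $0$. The hypotheses are preserved, and Lemma 2.1(b) lets us descend the conclusion.

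Let $g=\dim A$ and $H=H^1_{\rm dR}(A)$, with basis $e_i$. By semisimplicity, there is a horizontal surjection $H\to M_f\subset\overline{\mathbb Q}((t))$. A polarization turns this functional into a flat section $v=\sum v_ie_i$.

The $v_i$ are $\overline{\mathbb Q}(t)$-linear combinations of derivatives of $f$. So they lie in $R((t))$, where $R$ is the ring of integers of a number field $K$ with finitely many primes inverted. We enlarge $K$ and $R$ as needed. By Corollary 2.3, it suffices to prove that $v\in N\,H^1(A_t,\mathbb C)$.

The Hodge subspace $F^1\subset H$ contains no nonzero subconnection, because the polarization would make it unitary. Equivalently, the annihilator of $F^1$ and finitely many of its derivatives span $H^\vee$. This spreads out. Hence, for almost all primes $\mathfrak p$ of $R$, with residue field $\mathbb F$,

$$\text{a flat section of }H\text{ over }\mathbb F((t))\text{ that lies in }F^1\text{ is zero.}\tag{8}$$

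**Step 2: a closed form on the total space.** Let $\mathcal A$ be the semiabelian model of $A$ near $0$. Choose an affine neighbourhood $W_0$ of its zero section, with étale coordinates $t,x_1,\dots,x_g$ such that the $x_i$ vanish on the zero section. Complete its generic fibre to a finite affine cover $\{W_j\}$ of $A$.

Write $\nabla_\partial e=\mathsf a e$, where $e$ is the column of the $e_i$. On each $W_j$, choose a column $\omega_j$ of absolute $1$-forms whose restrictions to the fibres are closed and represent $e$. By the definition of the Gauss–Manin connection, $d\omega_j=dt\wedge(\mathsf a\omega_j+dq_j)$ for a column of functions $q_j$. Replacing $\omega_j$ by $\omega_j+q_j\,dt$, we obtain

$$d\omega_j=dt\wedge\mathsf a\,\omega_j.$$

On $W_0\cap W_j$, write $\omega_0-\omega_j=dh_j-\mathsf ah_j\,dt+c_j\,dt$. Applying $d$ shows that $dc_j\wedge dt=0$. So $c_j$ has entries in $K(t)$, and we absorb $c_j\,dt$ into $\omega_j$.

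Spread these data out over $R$. The row vector $v$ satisfies $v'=-v\mathsf a$. Therefore the forms $\eta_j=v\,\omega_j$, which are defined over $R((t))$, satisfy

$$d\eta_j=0,\qquad\eta_0-\eta_j=d(vh_j).\tag{9}$$

**Step 3: the Cartier operator.** Reduce modulo a prime $\mathfrak p$ as in (8), of characteristic $p$. The variety $A_{\mathbb F((t))}$ has local $p$-bases consisting of $t$ and relative étale coordinates. So the Cartier operator $\mathbf C$ acts on its closed absolute $1$-forms, and it kills exact forms. By (9), the $\mathbf C\eta_j$ glue to a global absolute $1$-form $\zeta$.

We claim that $\zeta$ is closed. Put $x_0=t$ and expand in characteristic zero:

$$\eta_0=\sum_m\sum_{i=0}^g c_{m,i}\,x^m\frac{dx_i}{x_i},\qquad c_{m,i}\in R.$$

Closedness means that $m_ic_{m,l}=m_lc_{m,i}$ for all $m,i,l$. Apply this to $pm$ and cancel $p$ in $R$. We obtain $m_ic_{pm,l}=m_lc_{pm,i}$. The coefficients of $\zeta$ are the $p$-th roots of the reductions of the $c_{pm,i}$, so $\zeta$ is closed.

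The relative part of $\zeta$ is a global $1$-form, so its class lies in $F^1$. This class is flat, because it lifts to the closed absolute form $\zeta$. By (8), it is zero. Therefore

$$c_{pm,i}\equiv0\pmod{\mathfrak p}\qquad\text{for all }m\text{ and all }i\ge1.\tag{10}$$

**Step 4: the special fibre.** Let $Z=W_0\cap\mathcal A_0$. The étale coordinates identify the completion of $\mathcal O(W_0)$ along $t=0$ with $\mathcal O(Z)[[t]]$. Modulo $dt$, write $\eta_0=\sum_nt^n\alpha_n$, where the $\alpha_n$ are closed algebraic $1$-forms on $Z$.

By (10) with $m_0=0$, the Cartier operator kills $\alpha_0$ modulo almost every prime. So these reductions are locally exact. By $(*)$, $\alpha_0$ is exact.

Let $\gamma$ be a loop in $Z(\mathbb C)$. For small $t$, let $\gamma_t\subset A_t$ be the nearby loop with the same coordinates $x_1,\dots,x_g$. Then

$$\langle v,\gamma_t\rangle=\int_{\gamma_t}\eta_0=\sum_nt^n\int_\gamma\alpha_n.$$

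The left side is constant because $v$ is flat. It therefore equals $\int_\gamma\alpha_0$, which is $0$.

The map $H_1(Z)\to H_1(\mathcal A_0)$ is surjective, since $Z$ is a dense open subset of a smooth variety. For a semiabelian model, $H_1(\mathcal A_0,\mathbb C)$ is the space of local monodromy invariants in $H_1(A_t,\mathbb C)$ [SGA7, Exp. IX, §2]. Thus $v$ annihilates $\ker N\subset H_1(A_t,\mathbb C)$. This says exactly that $v\in N\,H^1(A_t,\mathbb C)$. ∎

### Proof of Corollary E

We first construct an abelian scheme; compare [CS]. Let $\mathbb W$ be the local system of flat sections of the module defined by $L$. It and all its Galois conjugates are summands of the cohomology of a smooth projective family. So they underlie polarizable complex variations [De87, 1.13].

In particular, they preserve nondegenerate Hermitian forms. For every monodromy element $\tau$ and every embedding $\sigma$ of the trace field, we get $\overline{\sigma(\operatorname{tr}\tau)}=\sigma(\operatorname{tr}\tau^{-1})$. Hence the trace field is contained in a CM field $E$.

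By quasi-unipotence, the monodromy group contains a nontrivial unipotent element. The quaternion algebra that the group spans over $E$ is therefore split, and $\mathbb W$ is defined over $E$. It inherits a lattice from integral cohomology.

The unipotent element also shows that no conjugate of $\mathbb W$ is unitary. Each conjugate thus has two distinct Hodge indices. They are consecutive, by irreducibility and Griffiths transversality. Lemma 4.1 now gives an abelian scheme whose $H^1$ is a sum of conjugates of $\mathbb W$.

Spread this scheme out and specialize its constants to $\overline{\mathbb Q}$. This does not change the local system. Theorem D then proves the first assertion.

For the second assertion, take one of the rank-two systems of [FLQ, §5] that lie outside their hypergeometric category. Place a point with nontrivial unipotent monodromy at $0$. After multiplication by a power of $t$, a nonzero invariant solution is a series $f\in\overline{\mathbb Q}[[t]]$ in the image of $N$.

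By the construction above and Theorem B, $f\in\mathcal D_3$. Since $f$ generates the module, the argument of [FLQ, §3.2] shows that $f$ is not a polynomial in algebraic functions and algebraic pullbacks of hypergeometric series. ∎

## References

- [AKM] Y. Abdelaziz, C. Koutschan, J.-M. Maillard, *On Christol's conjecture*, J. Phys. A 53 (2020).
- [An89] Y. André, *G-functions and Geometry*, Vieweg, 1989.
- [An92] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).
- [BBCHM] A. Bostan, S. Boukraa, G. Christol, S. Hassani, J.-M. Maillard, *Ising n-fold integrals as diagonals of rational functions and integrality of series expansions*, J. Phys. A 46 (2013); long version, arXiv:1211.6031.
- [BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).
- [Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).
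- [BY] A. Bostan, S. Yurkevich, *On a class of hypergeometric diagonals*, Proc. Amer. Math. Soc. 150 (2022).
- [Ch85] G. Christol, *Diagonales de fractions rationnelles et équations de Picard–Fuchs*, Groupe d'étude d'analyse ultramétrique 12 (1984/85).
- [Ch87] G. Christol, *Fonctions hypergéométriques bornées*, Groupe d'étude d'analyse ultramétrique 14 (1986/87).
- [Ch90] G. Christol, *Globally bounded solutions of differential equations*, Lecture Notes in Math. 1434 (1990).
- [CS] K. Corlette, C. Simpson, *On the classification of rank-two representations of quasiprojective fundamental groups*, Compositio Math. 144 (2008).
- [De71] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [De87] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67 (1987).
- [DL] J. Denef, L. Lipshitz, *Algebraic power series and diagonals*, J. Number Theory 26 (1987).
- [Fe] R. Fedorov, *Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles*, IMRN (2018).
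- [FLQ] J. Fresán, Y. H. J. Lam, Y. Qin, *On Siegel's problem and Dwork's conjecture for G-functions*, arXiv preprint, 2025.
- [FY] F. Fürnsinn, S. Yurkevich, *Algebraicity of hypergeometric functions with arbitrary parameters*, Bull. London Math. Soc. 56 (2024).
- [HKM] A. Harder, J. Kramer-Miller, *The diagonal and Hadamard grade of hypergeometric functions*, arXiv:2504.10354.
- [HMZ] S. Hassani, J.-M. Maillard, N. Zenine, *On the diagonals of rational functions: the minimal number of variables*, arXiv:2502.05543.
- [Ka] N. Katz, *Rigid Local Systems*, Ann. of Math. Studies 139, 1996.
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, 1973.
- [Li] D. Litt, *Irrationality and differential equations: the work of Calegari, Dimitrov, and Tang*, arXiv:2611.31507.
- [LL] Y. H. J. Lam, D. Litt, *Algebraicity and integrality of solutions to differential equations*, arXiv:2501.13175.
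- [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [SGA7] A. Grothendieck, *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288, 1972.
- [SZ] J. Steenbrink, S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. 80 (1985).
- [vG] B. van Geemen, *Half twists of Hodge structures of CM-type*, J. Math. Soc. Japan 53 (2001).
- [Zu] S. Zucker, *Hodge theory with degenerating coefficients*, Ann. of Math. 109 (1979).
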